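\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Pro}[1]{\mathbb{P}\left[\,#1\,\right]}
\newcommand{\Af}{\mathcal{A}_f}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Phase Coexistence for Bootstrap Percolation\\ in Dimension Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In bootstrap percolation a vertex becomes infected, permanently, once the number of its infected neighbours reaches its threshold. On sparse inhomogeneous random graphs the infected fraction obeys a law of large numbers, and outbreaks from a sublinear number of seeds are caused by vertices of very high degree.

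We show that geometry alone produces such outbreaks. For every $d\ge3$ there is an open set of parameters for which the $d$-neighbour process on the randomly diluted lattice $\ZZ^d$, with a positive density of random seeds, has two phases. In a box of side $n$ it infects almost nothing if the exterior is healthy, and almost everything if the exterior is infected. Adding $n^{d-2+o(1)}$ well-placed seeds turns the first phase into the second. The same holds for the zero-temperature random field Ising model driven by an increasing field. Thus this model has an ordered phase at weak Gaussian disorder in every dimension $d\geq 3$, in the sense that boundary conditions determine the bulk magnetization. This is an out-of-equilibrium counterpart of Imbrie's theorem on ground states.
\end{abstract}

\section{Introduction}

Let $G$ be a graph in which each vertex $v$ has a \emph{threshold} $r_v$. \emph{Bootstrap percolation} on $G$ starts from a set of infected vertices, the \emph{seeds}. In every round it infects each vertex $v$ that has at least $r_v$ infected neighbours, and no vertex recovers. We write $\Af$ for the set of vertices that are ever infected. The process goes back to Chalupa, Leath and Reich~\cite{CLR}.

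On sparse random graphs the size of $\Af$ is well understood. Janson, {\L}uczak, Turova and Vallier~\cite{JLTV} treated the binomial random graph. Amini, Fountoulakis and Panagiotou~\cite{AFP} proved a law of large numbers for inhomogeneous random graphs of rank one, and this was extended to directed graphs and more general kernels in~\cite{DMP,DL}. The limit is given by the least solution of a fixed-point equation, which describes the process near a typical vertex. It is also shown in~\cite{AFP}, building on~\cite{AF}, that if the degrees follow a power law with exponent in $(2,3)$, then a sublinear number of seeds causes an outbreak whose limiting size does not depend on that number. Fountoulakis, Kang, Koch and Makai~\cite{FKKM} showed that in this model such outbreaks occur essentially only for heavy-tailed degrees. The outbreaks in the geometric model of Koch and Lengler~\cite{KL} also rely on a heavy tail.

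This leaves a basic question about networks with geometry and bounded degrees. Is the final fraction determined by the local structure, or can a vanishing proportion of the vertices decide it? The question is of interest when the randomness is non-degenerate, that is, when arbitrarily large regions of seeds and arbitrarily large immune regions both occur. One might then expect an unstable healthy phase to have been destroyed already by its own large seeds, and a stable one to be protected by its immune regions.

The simplest random graph with geometry is $\ZZ^d$ with each site deleted with probability $q$. Let seeds have density $p$ and let the threshold be $d$. This is the \emph{polluted} bootstrap percolation of Gravner and McDonald~\cite{GM}. For $q=0$ everything is infected whenever $p>0$~\cite{Sch}. For $d=2$ the final density changes from near $1$ to near $0$ when $q$ is of order $p^2$~\cite{GM}. For $d=3$, Gravner, Holroyd and Sivakoff~\cite{GHS} showed that it tends to $1$ if $q\ll p^3\log^{-3}(1/p)$ and to $0$ if $q\ge Cp^2$. Ding, Yang and Zhuang~\cite{DYZ} then proved that it tends to $0$ as soon as $q\ge Cp^d$, in every dimension.

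Bootstrap percolation with random thresholds also describes the zero-temperature random field Ising model in a slowly increasing external field. This is the standard model of hysteresis, due to Sethna et al.~\cite{Sethna}. Simulations indicate that for $d\ge3$ it undergoes a transition as the disorder is weakened~\cite{PDS}. In equilibrium the corresponding facts are classical. Boundary conditions have no effect on the bulk in two dimensions~\cite{AW}, and they determine it at weak disorder in three dimensions~\cite{Imb,BK}. For the driven model, Ding, Yang and Zhuang~\cite{DYZ} located the field at which most spins flip for $d=2,3$, in the limit of vanishing disorder. To our knowledge, no ordered phase has been established for it at any fixed Gaussian disorder.

In this paper we prove that both models have a region of phase coexistence in every dimension $d\ge3$. In this region the healthy phase survives all the seeds that occur in the infinite lattice, however large their clusters. Yet almost none of it is locally protected: it is destroyed by an infected boundary, and even by a thickened flat set of codimension two. Such behaviour is known for certain directed rules, by Toom's stability theorem~\cite{Toom}. Here the rule is the symmetric nearest-neighbour threshold rule. The low density of the healthy phase is the result of~\cite{DYZ} quoted above. Our contribution is its instability, which we prove for a general class of threshold distributions.

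\paragraph{Notation}
We write $[d]=\{1,\dots,d\}$, and $e_1,\dots,e_d$ for the unit vectors. Unless we indicate otherwise, $|x|$, distances and diameters refer to the maximum norm. We set $Q(v,R)=\{x\in\ZZ^d:|x-v|\le R\}$ and $\Lambda_n=Q(0,n)$. Convergence in probability is denoted by $\stackrel{p}{\to}$, and \emph{a.a.s.} means with probability tending to $1$ as $n\to\infty$.

\section{Models and Results}

\subsection{Random Thresholds and Boundary Conditions}

Let the thresholds $(r_v)_{v\in\ZZ^d}$ be independent and identically distributed in $\{0,1,2,\dots\}\cup\{\infty\}$. The seeds are the sites with $r_v=0$. Let $\Af^-(n)\subseteq\Lambda_n$ be the final set when the sites outside $\Lambda_n$ are never infected. Let $\Af^+(n)\subseteq\Lambda_n$ be the final set when they are all infected from the start.

\begin{definition}
A set $F\subseteq\ZZ^d$ is a \emph{fort in} $U$ if every $v\in F\cap U$ has fewer than $r_v$ neighbours outside $F$. A fort in $\ZZ^d$ is simply called a \emph{fort}.
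\end{definition}

The term is taken from~\cite{BPP}. The sites that are never infected form a fort, and a fort that is healthy at the start stays healthy. We set
\[
\theta^-=\Pro{0\text{ is eventually infected in }\ZZ^d},\qquad
\theta^+=\Pro{0\text{ lies in no finite fort}}.
\]

\begin{proposition}\label{prop:lln}
For either sign, $\Pro{0\in\Af^\pm(n)}\to\theta^\pm$ and $|\Af^\pm(n)|/|\Lambda_n|\stackrel{p}{\to}\theta^\pm$.
\end{proposition}

Clearly $\theta^-\le\theta^+$. We speak of \emph{coexistence} if the inequality is strict.

\subsection{Results}

Call $v$ a \emph{helper} if $r_v\le d-1$ and an \emph{obstacle} if $r_v\ge d+1$. Our main theorem needs only a lower bound on the density of helpers and an upper bound on the density of obstacles.

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is $p_0>0$ with the following property. Suppose that for some $0<p\le p_0$
\begin{equation}\label{eq:hyp}
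\Pro{r_0\le d-1}\ge p\qquad\text{and}\qquad \Pro{r_0\ge d+1}\le p^{\,d-1/15}.
\end{equation}
Then the following hold.
\begin{enumerate}
\item[(i)] $\theta^+\ge1-p$.
\item[(ii)] There are sets $S_n\subseteq\Lambda_n$, depending only on $d$, $p$ and $n$, with $|S_n|=n^{d-2+o(1)}$ and the following property. Infect initially, in addition to the seeds, all sites of $S_n$ that are not obstacles, and keep the exterior of $\Lambda_n$ healthy. Then the fraction of $\Lambda_n$ that is eventually infected tends to $\theta^+$ in probability.
\end{enumerate}
\end{theorem}

The point is that the exponent in~\eqref{eq:hyp} is smaller than $d$. Obstacles can therefore be numerous enough to stop the spread from the random seeds, and still fail to protect anything from outside.

Consider first the \emph{diluted lattice}, in which $r_v$ equals $0$, $\infty$ and $d$ with probabilities $p$, $q$ and $1-p-q$, respectively. By~\cite[Theorem 1.4]{DYZ}, there is a constant $C_d$ such that
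\begin{equation}\label{eq:dyz1}
\lim_{p\to0}\ \sup_{q\ge C_dp^d}\theta^-=0 .
\end{equation}

\begin{theorem}\label{thm:diluted}
Let $d\ge3$ and $\delta>0$. If $p$ is small enough and
\[
C_d\,p^d\le q\le p^{\,d-1/15},
\]
then the diluted lattice satisfies $\theta^-\le\delta$ and $\theta^+\ge1-\delta$. In particular, $n^{d-2+o(1)}$ additional seeds raise the limiting infected fraction of $\Lambda_n$ from at most $\delta$ to at least $1-\delta$.
\end{theorem}

In three dimensions the additional seeds lie along straight lines, and their number is $|\Lambda_n|^{1/3+o(1)}$. The theorem can also be phrased without special seeds. Add $d$ new vertices of threshold $d$ to the diluted box and join them to all remaining sites of $S_n$. This does not change the local limit of the graph. But a.a.s.\ the random seeds infect the new vertices, which then infect their neighbours in $S_n$. So the law of large numbers changes from $\theta^-$ to $\theta^+$.

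The theorem also accounts for the gap between the exponents $2$ and $3$ in~\cite{GHS}. No argument that shields the origin from the exterior of a bounded set can reach the exponent $3$.

\subsection{The Driven Random Field Ising Model}

Let $(h_v)_{v\in\ZZ^d}$ be independent standard Gaussian variables, and let $\eps>0$. All spins start at $-1$ and the external field $M$ is raised from $-\infty$. The spin at $v$ flips to $+1$ as soon as $M+\eps h_v$ plus the sum of the neighbouring spins is non-negative. The set of plus spins at field $M$ is then the final set of bootstrap percolation with thresholds
\[
r_v=\min\{s\in\{0,1,2,\dots\}:\ 2s-2d+M+\eps h_v\ge0\}.
\]
By Proposition~\ref{prop:lln}, the magnetization of a large box with all exterior spins fixed to $\pm1$ tends to $\mu^\pm(M,\eps):=2\theta^\pm-1$. Both quantities refer to the same, rising, branch of the hysteresis loop. Set $c(s)=2\sqrt s/(1+\sqrt s)$. By~\cite[Theorem 1.3(i)]{DYZ},
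\begin{equation}\label{eq:dyz2}
\lim_{\eps\to0}\mu^-(M,\eps)=-1\qquad\text{for every }M<c(d).
\end{equation}

\begin{theorem}\label{thm:rfim}
Let $d\ge3$. Uniformly for $M$ in compact subsets of $\big(c(d-\frac1{15}),\,c(d)\big)$,
\[
\mu^-(M,\eps)\to-1\qquad\text{and}\qquad \mu^+(M,\eps)\to+1\qquad\text{as }\eps\to0 .
\]
On the other hand, if $\eps\ge4d^2$, then $\mu^-(M,\eps)=\mu^+(M,\eps)$ for every $M$.
\end{theorem}

Thus the driven model has a disorder-induced phase transition. For every sufficiently small $\eps$ there is a whole interval of fields with coexistence, and for large $\eps$ there is none.

We do not prove that $\mu^-$ is a discontinuous function of $M$, and we do not settle the related question of~\cite{DYZ} whether a global avalanche occurs. We also do not find the full extent of the coexistence region; we have no reason to think that $1/15$ is optimal.

\subsection{Outline}

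We show that a fort containing a typical site is infinite, by walking inside it. Fix a coordinate axis. Whenever the walk cannot advance in any of the other $d-1$ coordinates, it is on a convex edge of the fort, parallel to that axis. Such an edge contains no helper, so it is short. An obstacle can stop the walk at one end of the edge, but it takes two nearly collinear obstacles to stop it at both ends. Under~\eqref{eq:hyp} such pairs are rare, even where single obstacles are common.

Rare defects still occur, on all scales, and the walk has to avoid them. It does so by changing the distinguished axis for a while. This needs a third coordinate, and it is the reason for the assumption $d\ge3$.

In Section~\ref{sec:forts} we state the resulting property of forts as Theorem~\ref{thm:step} and deduce all our results from it. Section~\ref{sec:proof} contains its proof and some auxiliary lemmas. Following paths along which linear functions increase is an idea of Toom~\cite{Toom}. Sorting defects into levels at which they are isolated is a standard device; see~\cite{Gacs} and, for bootstrap percolation, \cite{BBMS}. That infection can get round sparse obstacles when $d\ge3$ was shown for threshold two, by a different method, by Gravner and Holroyd~\cite{GH}.

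\section{Walks in Forts}\label{sec:forts}

From now on $d\ge3$, condition~\eqref{eq:hyp} holds, and $p$ is sufficiently small in terms of $d$. We set
\[
\ell=\lceil 2dp^{-1}\log(1/p)\rceil,\qquad m=\lceil p^{-1/14}\rceil,\qquad N=210(d+1),\qquad K=10^6d^2m^4,
\]
and we assume that $m\ge20d$. For \emph{levels} $t=0,1,2,\dots$ we define
\[
R_0=600d^3N\ell,\qquad R_{t+1}=2^tKR_t,\qquad D_t=20mR_t,\qquad a_t=\frac{2-2^{-t}}{200d^2}.
\]
Finally, let $\tau=\lceil R_0/m\rceil$.

\begin{definition}
A \emph{heading} is a pair $(k,\sigma)$ with $k\in[d]$ and $\sigma\in\{-1,1\}^{[d]\setminus\{k\}}$. The \emph{progress} of $\Delta\in\ZZ^d$ for this heading is $\pi(\Delta)=\sum_{j\ne k}\sigma_j\Delta_j$. For $0<a\le1/(100d^2)$ we set
\[
\cC_a(k,\sigma)=\big\{\Delta\in\ZZ^d:\ \pi(\Delta)>0\ \text{ and }\ |\Delta_k|\le m\sigma_j\Delta_j+a\pi(\Delta)\text{ for all }j\ne k\big\}.
\]
\end{definition}

The cone $\cC_a(k,\sigma)$ is closed under addition, and each of its elements satisfies
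\begin{equation}\label{eq:cone}
\sigma_j\Delta_j\ge-\frac am\,\pi(\Delta)\quad\text{for all }j\ne k,\qquad\qquad |\Delta|\le m\,\pi(\Delta).
\end{equation}
The first inequality is immediate. It gives $|\Delta_j|\le2\pi(\Delta)$ for $j\ne k$. To bound $|\Delta_k|$, use an index $j$ with $\sigma_j\Delta_j\le\pi(\Delta)/2$.

We say that two distinct sites are \emph{aligned} if they differ by at most $2\ell$ in one coordinate and by at most $1$ in each of the others.

\begin{definition}\label{def:defects}
The set $B_0$ consists of the sites $v$ for which $Q(v,2R_0)$ contains one of the following:
\begin{enumerate}
\item[1.] $\ell$ consecutive sites parallel to an axis, none of which is a helper;
\item[2.] two aligned obstacles;
\item[3.] more than $N$ obstacles whose $j$th coordinates, for some $j$, lie among $\tau+1$ consecutive integers.
\end{enumerate}
The set $B_{t+1}$ consists of the sites $v$ for which $B_t\cap Q(v,R_{t+1})$ has diameter greater than $8R_t$. A site is \emph{clear} if it is not an obstacle and its distance from $B_t$ exceeds $D_t$ for every $t\ge0$.
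\end{definition}

For $F\subseteq\ZZ^d$ let
\[
F_t=\{v\in F:\ v\text{ is not an obstacle, and }\dist(v,B_i)>D_i\text{ for all }i<t\}.
\]
A clear site of $F$ belongs to $F_t\setminus B_t$ for every $t$. The following deterministic statement is the core of the paper.

\begin{theorem}\label{thm:step}
Let $v\in F_t\setminus B_t$, where $F$ is a fort in $Q(v,2R_t)$. Then for every heading $(k,\sigma)$ there is $w\in F_t$ with
\[
w-v\in\cC_{a_t}(k,\sigma)\qquad\text{and}\qquad|w-v|\le R_t .
\]
If $t\ge1$, then $w$ can be chosen so that in addition $\pi(w-v)\ge R_t/(8m)$.
\end{theorem}

We call the move from $v$ to $w$ a \emph{step of level $t$}. We will also use two lemmas about the defects, which are proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:prob}
For every $t\ge0$ we have $\Pro{\dist(0,B_t)\le2D_t}\le p^{\,3/2+2^t/7}$.
\end{lemma}

\begin{lemma}\label{lem:path}
Suppose that $\dist(v,B_i)>2D_i$ for all $i\ge t$. Then every nearest-neighbour path from $v$ that leaves $Q(v,R_t)$ contains a clear site of $Q(v,R_t)$.
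\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{The infected boundary}

Suppose that the origin is clear and lies in a fort $F$. For each $t\ge1$, Theorem~\ref{thm:step} gives a site $w\in F$ with $\pi(w)\ge R_t/(8m)$. Hence $F$ is infinite. By Lemma~\ref{lem:prob} and~\eqref{eq:hyp},
\[
1-\theta^+\le\Pro{0\text{ is not clear}}\le p^{\,d-1/15}+\sum_{t\ge0}p^{\,3/2+2^t/7}\le p .
\]
This proves part (i).

\subsubsection{Seeds of codimension two}

Here $p$ is fixed and $n\to\infty$. Let $t=\lceil\log_2(2d\log n)\rceil$. Then $R_t=n^{o(1)}$, and by Lemma~\ref{lem:prob} a.a.s.\ $B_t\cap\Lambda_n=\emptyset$. Define vectors in $\RR^2$ by
\[
u_i=\omega_i\Big(\cos\frac{i\pi}d,\ \sin\frac{i\pi}d\Big),\qquad \omega_1=\omega_2=1,\qquad\omega_i=\frac1{2dm}\quad\text{for }3\le i\le d .
\]
Let $Lx=\sum_ix_iu_i$, so that $\|Lx\|_2\le3|x|$. With $b=\lfloor n/\log n\rfloor$ and $W=45d^2m^2R_t$, we set
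\[
S_n=\big\{x\in\Lambda_n:\ \|L(x-y)\|_2<W\text{ for some }y\in b\ZZ^d\cap\Lambda_n\big\}.
\]
Since $u_1$ and $u_2$ are linearly independent, for given $y$ and $x_3,\dots,x_d$ there are $O(W^2)$ choices of $(x_1,x_2)$. It follows that $|S_n|=n^{d-2+o(1)}$.

Run the process described in part (ii), and let $F$ be the complement in $\ZZ^d$ of its final set. Then $F$ is a fort in $\Lambda_n$, and $F_t\cap S_n=\emptyset$. Let $H=30d^2m^2b+3R_t=o(n)$.

\begin{claim}\label{clm:steer}
If $B_t\cap\Lambda_n=\emptyset$, then $F$ contains no clear site $v$ with $Q(v,H)\subseteq\Lambda_n$.
\end{claim}

\begin{proof}
Suppose that $v$ is such a site. Choose $y\in b\ZZ^d\cap\Lambda_n$ with $|v-y|\le b$, and set $f(x)=\|L(x-y)\|_2$. We walk from $v$ by steps of level $t$ so as to decrease $f$.

Let $x$ be the current site. It lies in $F_t$, so $f(x)\ge W$. Set $\xi=L(x-y)/f(x)$ and $g_i=\langle\xi,u_i\rangle$. The lines spanned by the $u_i$ make angles of at least $\pi/d$ with each other. Hence $|g_i|<\omega_i/d$ holds for at most one $i$. Choose $k$ so that $|g_k|$ is minimal. Then
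\[
|g_k|\le\frac1{2dm},\qquad |g_j|\ge\frac1{2d^2m}\quad\text{for all }j\ne k,
\]
and some $j^*\in\{1,2\}\setminus\{k\}$ satisfies $|g_{j^*}|\ge1/d\ge2m|g_k|$.

Let $\sigma_j=-\operatorname{sign}(g_j)$, and make a step $\Delta$ with heading $(k,\sigma)$. The numbers $\delta_j=\sigma_j\Delta_j+a_t\pi(\Delta)/m$ satisfy $m\delta_j\ge|\Delta_k|$ and $\sum_{j\ne k}\delta_j\ge\pi(\Delta)$. As $\sum_j|g_j|\le3$, we obtain
\begin{align*}
\langle\xi,L\Delta\rangle&\le-\sum_{j\ne k}|g_j|\delta_j+m|g_k|\delta_{j^*}+\frac{3a_t}m\pi(\Delta)\\
&\le-\frac12\sum_{j\ne k}|g_j|\delta_j+\frac{3a_t}m\pi(\Delta)\ \le\ -\frac{\pi(\Delta)}{5d^2m}.
\end{align*}
By~\eqref{eq:cone} we have $\|L\Delta\|_2^2\le9mR_t\pi(\Delta)$. Therefore
\[
f(x+\Delta)-f(x)\le\langle\xi,L\Delta\rangle+\frac{\|L\Delta\|_2^2}{2f(x)}\le-\frac{\pi(\Delta)}{10d^2m}\le-\frac{|\Delta|}{10d^2m^2}.
\]
Since $f(v)\le3b$ and $f\ge0$, the total length of the walk never exceeds $30d^2m^2b$. So the cube of radius $2R_t$ about the current site stays in $\Lambda_n$, and a further step is always possible. But every step has length at least $1$, which is a contradiction.
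\end{proof}

Now fix a level $s$ and assume that $B_t\cap\Lambda_n=\emptyset$. Consider a site $v\in F$ such that $Q(v,H+R_s)\subseteq\Lambda_n$ and $\dist(v,B_i)>2D_i$ for all $i\ge s$. By Lemma~\ref{lem:path} and Claim~\ref{clm:steer}, the connected component of $v$ in $F$ lies in $Q(v,R_s)$. This component is therefore a finite fort. By the ergodic theorem and Lemma~\ref{lem:prob}, the healthy fraction of $\Lambda_n$ is a.a.s.\ at most
\[
1-\theta^++\sum_{i\ge s}p^{\,3/2+2^i/7}+o(1).
\]
Conversely, fix $R$. A site $v$ stays healthy if it lies in a fort contained in $Q(v,R)$ and this cube misses $S_n$. Only $o(n^d)$ such cubes meet $S_n$. So the healthy fraction is a.a.s.\ at least
\[
\Pro{0\text{ lies in a fort contained in }Q(0,R)}-o(1).
\]
Letting $s$ and $R$ tend to infinity proves part (ii).\qed

\subsection{Proofs of Theorems~\ref{thm:diluted} and~\ref{thm:rfim}}

In the diluted lattice the helpers are the seeds and the obstacles are the deleted sites. So Theorem~\ref{thm:diluted} follows from Theorem~\ref{thm:main}, Proposition~\ref{prop:lln} and~\eqref{eq:dyz1}.

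In the random field Ising model, $v$ is a helper if $\eps h_v\ge2-M$ and an obstacle if $\eps h_v<-M$. For fixed $0<M<2$ and $\eps\to0$, these events have probabilities
\[
p=\exp\Big(-(1+o(1))\frac{(2-M)^2}{2\eps^2}\Big)\qquad\text{and}\qquad q=\exp\Big(-(1+o(1))\frac{M^2}{2\eps^2}\Big).
\]
The inequality $M>c(d-1/15)$ is equivalent to $M^2/(2-M)^2>d-1/15$. For such $M$, condition~\eqref{eq:hyp} holds when $\eps$ is small, and so $\mu^+\to1$. The statement about $\mu^-$ is~\eqref{eq:dyz2}. Uniformity follows because both quantities are non-decreasing in $M$.

Now let $\eps\ge4d^2$. A site $v\in\Af^+(n)\setminus\Af^-(n)$ satisfies $1\le r_v\le2d$. In the process with infected exterior, it has a neighbour outside $\Af^-(n)$ that is infected before it. Tracing such neighbours backwards gives a self-avoiding path from $v$ to the boundary of $\Lambda_n$ whose thresholds all lie in $[1,2d]$. We have
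\[
\Pro{1\le r_0\le2d}\le\frac{4d}{\eps\sqrt{2\pi}}<\frac1{2d}.
\]
A union bound over paths shows that $\Pro{0\in\Af^+(n)\setminus\Af^-(n)}\to0$. Hence $\theta^+=\theta^-$.\qed

\section{Proof of Theorem~\ref{thm:step}}\label{sec:proof}

The proof is by induction on $t$. The definitions are symmetric under reflections, so we may assume throughout that the given heading $(k,\sigma)$ has $\sigma_j=1$ for all $j\ne k$.

\subsection{The Lowest Level}

A site of $F_0$ at which the fort condition holds has at most $d-1$ neighbours outside $F$. If it is a helper, it has at most $d-2$. We call the sites $x+e_j$, $j\ne k$, the \emph{forward neighbours} of $x$. An obstacle \emph{guards} $x$ if it has the form $x+se_k$ or $x+se_k+e_j$, with $|s|\le\ell$ and $j\ne k$. Two obstacles that guard the same site are aligned.

\begin{lemma}\label{lem:edge}
Let $x\in F_0$, where $F$ is a fort in $Q(x,\ell)$. Suppose that at most one obstacle guards $x$, and that each of the two segments $\{x\pm se_k:1\le s\le\ell\}$ contains a helper. Then $x+se_k+e_j\in F_0$ for some $j\ne k$ and some $|s|\le\ell$. If no obstacle guards $x$, then we may require either that $s\ge0$ or that $s\le0$.
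\end{lemma}

\begin{proof}
Call a site of $F_0$ an \emph{exit} if it has a forward neighbour in $F_0$. Let $y\in F_0\cap Q(x,\ell)$ be a site that is not an exit and has no obstacle among its forward neighbours. Then its $d-1$ forward neighbours lie outside $F$. Consequently
\begin{equation}\label{eq:edge}
y\text{ is not a helper, and }y+e_k,\ y-e_k\in F .
\end{equation}

We may assume that $x$ is not an exit. We choose a sign $\eta$ such that $x+\eta e_k\in F$ and no obstacle $o$ guarding $x$ has $\eta(o_k-x_k)>0$. There are three cases.
\begin{itemize}
\item If no obstacle guards $x$, then either sign will do, by~\eqref{eq:edge}.
\item If $o$ guards $x$ and $o_k\ne x_k$, then~\eqref{eq:edge} still applies to $x$. We take the sign that points away from $o$.
\item If $o$ guards $x$ and $o_k=x_k$, then $o$ is a forward neighbour of $x$. The other $d-2$ forward neighbours lie outside $F$. So at least one of $x\pm e_k$ lies in $F$, and we take the corresponding sign.
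\end{itemize}
There is no obstacle among the sites $x+\eta se_k$, $1\le s\le\ell$, or among their forward neighbours. Suppose that none of these sites is an exit. Applying~\eqref{eq:edge} repeatedly, we find that they all lie in $F_0$ and that none is a helper. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step} for $t=0$]
Starting from $v$, we apply Lemma~\ref{lem:edge} repeatedly. When the current site is not guarded, we choose the sign of $s$ so as to move towards the hyperplane $x_k=v_k$. Let $\Delta$ be the total displacement. Each move increases one of the $\Delta_j$, $j\ne k$, by $1$ and leaves the others unchanged. We stop as soon as
\[
\pi(\Delta)=R_0\qquad\text{or}\qquad\min_{j\ne k}\Delta_j\ge\tau .
\]

After a move from an unguarded site, $|\Delta_k|$ is at most the larger of $\ell$ and its previous value. Any other move increases it by at most $\ell$. Thus $|\Delta_k|\le(1+g)\ell$, where $g$ is the number of moves made from guarded sites.

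As long as $|\Delta|\le R_0$, the hypotheses of Lemma~\ref{lem:edge} hold, because $v\notin B_0$. Moreover, before we stop, any obstacle $o$ that guards the current site lies in $Q(v,2R_0)$ and has $0\le o_j-v_j\le\tau$ for some $j\ne k$. There are at most $(d-1)N$ such obstacles. Each guards at most two sites of the walk, since $o$ can guard $x$ only if $\pi(o-x)\in\{0,1\}$. By induction on the number of moves, we therefore have throughout
\[
|\Delta_k|\le(1+2dN)\ell\le3dN\ell=a_0R_0,\qquad|\Delta|\le R_0 .
\]

If we stop because $\pi(\Delta)=R_0$, then $|\Delta_k|\le a_0\pi(\Delta)$ and $\Delta_j\ge0$ for all $j\ne k$. Otherwise $|\Delta_k|\le R_0\le m\tau\le m\Delta_j$ for all $j\ne k$. In both cases $\Delta\in\cC_{a_0}(k,\sigma)$.
\end{proof}

\subsection{Passing a Defect}

Assume now that Theorem~\ref{thm:step} holds at level $t$. We write $R$, $D$ and $a$ for $R_t$, $D_t$ and $a_t$, and we note that $8R\le D/50$. The next lemma shows that a walk which approaches an isolated defect can move to a position from which it cannot run into it.

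\begin{lemma}\label{lem:detour}
Let $x\in F_t$ and $z\in\ZZ^d$ satisfy $D-R<|x-z|\le D$. Suppose that $F$ is a fort in $Q(x,5mD)$ and that $B_t\cap Q(x,5mD)\subseteq Q(z,8R)$. Then there is $y\in F_t$ with $|y-x|\le4mD$ such that neither $y$ nor any point of $y+\cC_a(k,\sigma)$ lies in $Q(z,8R)$.
\end{lemma}

\begin{proof}
Choose $i\ne k$ with $|x_i-z_i|=|x-z|$ if there is such an index, and choose any $i\ne k$ otherwise. Let $J=[d]\setminus\{i,k\}$. This set is non-empty because $d\ge3$.

Define a new heading $(i,\sigma')$ by taking $\sigma'_j=1$ for $j\in J$, and choosing $\sigma'_k$ so that $\sigma'_k(x_k-z_k)=|x_k-z_k|$. Let $\pi'$ be its progress. Starting from $x$, we make steps of level $t$ with this heading, and we write $\Delta$ for the total displacement. We stop as soon as
\begin{equation}\label{eq:stop}
\Delta_j\ge3D\ \text{ for some }j\in J,\qquad\text{or}\qquad\sigma'_k\Delta_k\ge3mD .
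\end{equation}

\medskip\noindent\emph{The detour stays close to $x$.}
After every step, including the last, we have $\Delta\in\cC_a(i,\sigma')$. We also have $\Delta_j\le3D+R$ for $j\in J$, and $\sigma'_k\Delta_k\le3mD+R$. Hence $\pi'(\Delta)\le4mD$, and~\eqref{eq:cone} gives
\begin{equation}\label{eq:back}
\Delta_j\ge-D/50\quad\text{for }j\in J,\qquad\sigma'_k\Delta_k\ge-D/50 .
\end{equation}
The inequality defining the cone, applied with an index in $J$, gives $|\Delta_i|\le m(3D+R)+4amD\le4mD$. Thus $|\Delta|\le4mD$.

\medskip\noindent\emph{The detour avoids the defect.}
Suppose that $x+\Delta\in Q(z,8R)$. Then $|x_k-z_k|+\sigma'_k\Delta_k\le8R$. By~\eqref{eq:back} this gives $|x_k-z_k|\le D/25<|x-z|$. By the choice of $i$ we then have $|x_i-z_i|>D-R$, and so
\[
|\Delta_i|>D-9R>D/2 .
\]
On the other hand, $\sigma'_k\Delta_k\le8R$ and $\Delta_j\le2D$ for $j\in J$, so $\pi'(\Delta)\le2dD$. The inequality defining the cone, applied with the index $k$, now gives
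\[
|\Delta_i|\le8mR+2adD<D/2,
\]
which is a contradiction.

Thus no site of the detour lies in $B_t$, and a further step is possible until~\eqref{eq:stop} holds. This happens after finitely many steps, since $\pi'(\Delta)$ is bounded and increases by at least $1$ each time. Let $y=x+\Delta$ be the final site.

\medskip\noindent\emph{The defect cannot be reached from $y$.}
Suppose that $y+\Gamma\in Q(z,8R)$ with $\Gamma\in\cC_a(k,\sigma)$. For $j\in J$ we have, by~\eqref{eq:back},
\begin{equation}\label{eq:gamma}
\Gamma_j\le D+8R-\Delta_j\le2D .
\end{equation}
Also $\Gamma_i\le D+8R+4mD\le5mD$. Hence $\pi(\Gamma)\le6mD$.

If $\Delta_j\ge3D$ for some $j\in J$, then $\Gamma_j\le-D$ by~\eqref{eq:gamma}. But~\eqref{eq:cone} gives $\Gamma_j\ge-6aD$. If instead $\sigma'_k\Delta_k\ge3mD$, then $|\Gamma_k|\ge3mD-8R$. But for $j\in J$ the cone gives
\[
|\Gamma_k|\le m\Gamma_j+a\pi(\Gamma)\le2mD+6amD<3mD-8R .
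\]
So both alternatives in~\eqref{eq:stop} lead to a contradiction.
\end{proof}

\subsection{The Inductive Step}

Let $v\in F_{t+1}\setminus B_{t+1}$, where $F$ is a fort in $Q(v,2R_{t+1})$. Set
\[
\rho=\frac{R_{t+1}}{4m}=250000\,d^2\,2^tm^3R,\qquad E=4mD=80m^2R .
\]
If $B_t\cap Q(v,R_{t+1})$ is non-empty, let $z$ be one of its points. This set is then contained in $Q(z,8R)$, because $v\notin B_{t+1}$. Moreover $|v-z|>D$, because $v\in F_{t+1}$. Choose $T\in\{\rho,2\rho\}$ with $|T-\pi(z-v)|\ge\rho/2$. If the set is empty, take $T=\rho$ and ignore all references to $z$ below.

Starting from $v$, we make steps of level $t$ with heading $(k,\sigma)$. The first time we are within distance $D$ of $z$, if this ever happens, we move to the site $y$ given by Lemma~\ref{lem:detour}. We then resume the steps with heading $(k,\sigma)$. Let $\Gamma$ be the sum of all steps made with this heading, and let $\Delta$ be the displacement of the detour, with $\Delta=0$ if there is none. We stop as soon as $\pi(\Gamma)\ge T$.

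At all times $\pi(\Gamma)\le T+dR$ and $|\Delta|\le E$. By~\eqref{eq:cone}, the walk stays in $Q(v,3m\rho)$, which is at distance more than $m\rho>5mD$ from the complement of $Q(v,R_{t+1})$. So the hypotheses of Lemma~\ref{lem:detour} hold when we use it. Before the detour, the walk is at distance more than $D-R$ from $z$. After the detour, it avoids $Q(z,8R)$ by that lemma. Hence it never visits $B_t$, and all the steps are possible.

Let $w=v+\Gamma+\Delta\in F_t$ be the final site. Then $|w-v|\le R_{t+1}$ and
\[
|\pi(w-v)-T|\le dR+dE\le\rho/4 .
\]
In particular $\pi(w-v)\ge\rho/2=R_{t+1}/(8m)$. Furthermore $|\pi(w-z)|\ge\rho/4$, so $|w-z|\ge\rho/(4d)>2D$. It follows that $\dist(w,B_t)>D$, that is, $w\in F_{t+1}$.

Finally, $\Gamma\in\cC_a(k,\sigma)$. So for each $j\ne k$,
\[
|w_k-v_k|\le m\Gamma_j+a\pi(\Gamma)+E\le m(w_j-v_j)+a\pi(w-v)+2mE .
\]
Since
\[
(a_{t+1}-a_t)\,\pi(w-v)\ge\frac{2^{-t-1}}{200d^2}\cdot\frac\rho2>300m^3R>2mE,
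\]
we conclude that $w-v\in\cC_{a_{t+1}}(k,\sigma)$. This completes the proof of Theorem~\ref{thm:step}.\qed

\subsection{Auxiliary Lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:prob}]
Let $\beta_t=\Pro{B_t\cap Q(0,R_t)\ne\emptyset}$, and let $q\le p^{\,d-1/15}$ be the density of obstacles. As $p\to0$, both $\ell$ and $R_0$ are $p^{-1+o(1)}$, while $\tau=p^{-13/14+o(1)}$. We bound the probability that each structure of Definition~\ref{def:defects} occurs in $Q(0,3R_0)$.

For the first, it is at most $d(7R_0)^de^{-p\ell}\le p^{\,d-o(1)}$. For the second, it is at most
\[
(7R_0)^d\,d\,3^{d-1}(4\ell+1)\,q^2\le p^{\,d-17/15-o(1)} .
\]
For the third, there are at most $7dR_0$ slabs to consider. The expected number of obstacles in each is at most $q(7R_0)^{d-1}(\tau+1)\le p^{1/210-o(1)}$. So the probability is at most $7dR_0\,p^{N/210-o(1)}=p^{\,d-o(1)}$. Altogether, $\beta_0\le p^{\,d-17/15-o(1)}$.

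By induction, whether $v\in B_t$ depends only on the thresholds in $Q(v,2R_t)$. Cover $Q(0,2R_{t+1})$ by at most $(3\cdot2^tK)^d$ cubes of radius $R_t$. If $B_{t+1}$ meets $Q(0,R_{t+1})$, then $B_t$ meets two of these cubes whose centres are more than $6R_t$ apart. These two events are independent. Hence
\[
\beta_{t+1}\le(3\cdot2^tK)^{2d}\beta_t^2 .
\]
It follows that $\gamma_t:=(6\cdot2^tK)^{2d}\beta_t$ satisfies $\gamma_{t+1}\le\gamma_t^2$. Since $K^{2d}=p^{-4d/7+o(1)}$ and
\[
\frac{3d}7-\frac{17}{15}\ge\frac{16}{105}>\frac17,
\]
we have $\gamma_0\le p^{1/7}$ for small $p$, and so $\gamma_t\le p^{2^t/7}$. Finally, $Q(0,2D_t)$ is covered by $(41m)^d$ cubes of radius $R_t$, and
\[
(41m)^d\beta_t\le m^{-7d}\gamma_t\le p^{\,3/2+2^t/7}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
For $i=t,t-1,\dots,0$ we find a subpath in $Q(v,R_t)$ of diameter at least $R_i$, all of whose sites are at distance more than $D_j$ from $B_j$ for every $j\ge i$. For $i=t$ we take the initial segment of the path, up to its first site at distance $R_t$ from $v$.

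Suppose that we have such a subpath for $i+1$, and let $x$ be its first site. Stop it when it first reaches distance $R_{i+1}/2$ from $x$. As $x\notin B_{i+1}$, the set $B_i\cap Q(x,R_{i+1})$ lies in some cube $Q(z,8R_i)$. The stopped path has a site at distance at least $R_{i+1}/4$ from $z$. It therefore has a subpath of diameter at least $R_i$ that stays at distance more than $2D_i$ from $z$. This subpath is at distance more than $D_i$ from $B_i$, as required.

The subpath for $i=0$ contains two adjacent sites outside $B_0$. Adjacent sites are aligned, so one of the two is not an obstacle. That site is clear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
The set $\Lambda_n\setminus\Af^+(n)$ is the union of the forts contained in $\Lambda_n$. Let $Q(v,R)\subseteq\Lambda_n$. Then $v\notin\Af^+(n)$ if $v$ lies in a fort contained in $Q(v,R)$, and only if $v$ lies in some finite fort. Similarly, $v\in\Af^-(n)$ if $v$ is infected by the process restricted to $Q(v,R)$, and only if $v$ is infected by the process on $\ZZ^d$. Every infection in $\ZZ^d$ is caused by finitely many sites. So in both cases the sufficient condition increases to the necessary one as $R\to\infty$. This gives the convergence of the probabilities. Applying the ergodic theorem to these conditions, and then letting $R\to\infty$, gives the convergence of the fractions.
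\end{proof}

\end{document}
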